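\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[left=2cm,right=2cm,bottom=3cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jx}{\langle x\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Breather Solutions for the Capillary-Gravity Water Wave Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider two-dimensional irrotational water waves with gravity and surface tension over a fixed bottom $y=-1+b(x)$, and ask for breathers, i.e., solutions which are periodic in time and localized in space. For every positive surface tension, every period, every $\beta<1$ and every $\delta>0$ we construct an analytic bottom with $|b|+|b'|\le\delta(1+|x|)^{-\beta}$ over which the full nonlinear equations have a smooth breather of small amplitude. It decays faster than every power of $|x|$. For $\beta=1$ the statement is false. Each time harmonic of the breather is reflected by its own train of ripples on the bottom, and the phases of the ripples are found by a Borsuk--Ulam argument. The quasilinear terms are handled by a contraction in a space of functions which are holomorphic on a strip of decreasing width.
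\end{abstract}

\maketitle

\section{Introduction and Main Results}

We study the motion of an ideal fluid in the channel $\Omega(t)=\{(x,y)\in\R^2:-1+b(x)<y<\eta(x,t)\}$. The velocity potential $\phi$ and the surface elevation $\eta$ satisfy
\begin{equation}\label{ww}
\begin{cases}
\Delta\phi=0 & \text{in }\Omega(t),\\
\phi_y=b'\phi_x & \text{on } y=-1+b(x),\\
\eta_t=\phi_y-\eta_x\phi_x & \text{on } y=\eta(x,t),\\
\phi_t+\frac12|\nabla\phi|^2+g\eta=\tau\,\eta_{xx}(1+\eta_x^2)^{-3/2} & \text{on } y=\eta(x,t).
\end{cases}
\end{equation}
Here $g>0$ is the gravitational acceleration, $\tau>0$ is the surface tension, and the unit of length is the depth at infinity. There is no forcing and the bottom does not move. The question is whether \eqref{ww} can have a breather: a wave of finite energy which oscillates periodically for all times and sends nothing to infinity. We are not aware of an earlier example over any bottom. Our first theorem gives a positive answer, with a bottom that is as close to flat as we like. We write $\jx=1+|x|$.

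\begin{thm}\label{main}
Let $g,\tau,\omega,\delta>0$ and $\beta\in(0,1)$. There is an even, real-analytic function $b$ with
\[
|b(x)|+|b'(x)|\le\delta\jx^{-\beta}
\]
such that \eqref{ww} has a breather with minimal period $2\pi/\omega$ and $|\eta|+|\eta_x|\le\delta$.
\end{thm}

The range of $\beta$ is optimal. By the second theorem the statement fails for $\beta=1$ and $\delta\le\frac13$.

\begin{thm}\label{none}
Let $b$ be smooth with $|b(x)|+|xb'(x)|\le\frac12$ on $\R$. Then \eqref{ww} has no breather, of any period, with $|\eta|\le\frac13$ and $|\eta_x|\le\frac23$.
\end{thm}

In both statements the word breather has the following meaning.

\begin{defn}\label{breather}
A breather with period $T$ is a real-valued solution $(\eta,\phi)$ of \eqref{ww} with $\eta\not\equiv0$ which is smooth up to the boundary and $T$-periodic in $t$, and for which $\eta$, $\nabla\phi$, $\phi_t$ and all their derivatives are $O(\jx^{-N})$ for every $N$, uniformly in $y$ and $t$.
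\end{defn}

Theorem~\ref{main} follows from a more precise result. Over the flat bottom the linearized equations have the dispersion relation
\[
\Lambda(\xi)\coloneqq(g+\tau\xi^2)\,\xi\tanh\xi=(\text{frequency})^2 .
\]
For every $k\ge1$ there is exactly one $\xi_k>0$ with $\Lambda(\xi_k)=k^2\omega^2$, and $\cos(\xi_kx)\cos(k\omega t)$ is a linear standing wave. Every finite superposition of these waves is the core of a breather.

\begin{thm}\label{general}
Let $g,\tau,\omega,\delta>0$, $\beta\in(0,1)$ and $(\alpha_1,\dots,\alpha_n)\in\R^n\setminus\{0\}$. For every sufficiently small $\eps>0$ there are an even function $b$ and a breather of \eqref{ww} with period $2\pi/\omega$ such that
\begin{itemize}
\item[(i)] $b$ extends holomorphically to $|\Im z|<\frac12$, and $|b(z)|\le\delta\langle\Re z\rangle^{-\beta}$ there,
\item[(ii)] $\eta$ is even in $x$ and in $t$, and $|\partial_x^i\partial_t^j\eta|\le C_{ijN}\,\eps\jx^{-N}$ for all $i,j,N$, with $C_{ijN}$ independent of $\eps$,
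\item[(iii)] $\bigl|\eta(x,t)-\eps\sum_{k=1}^n\alpha_k\cos(\xi_kx)\cos(k\omega t)\bigr|\le\delta\eps$ for $|x|\le1/\delta$.
\end{itemize}
\end{thm}

\begin{rmk}
(a) The bottom is constructed together with the wave and depends on $\eps$. We make no claim of existence for a bottom that is given in advance.

(b) The surface tension may be arbitrarily small, but the proof needs $\tau>0$. The $k$-th harmonic feels the bottom only through a factor $e^{-2\xi_k}$. Since $\xi_k$ is of order $k^{2/3}$, this factor is much larger than the harmonic itself, for which we obtain the bound $e^{-k^{5/6}}$. For $\tau=0$ the wave number $\xi_k$ is of order $k^2$, and we leave this case open.
\end{rmk}

Let us describe the background. The known standing waves of the full equations are periodic in space. They were constructed by Nash--Moser methods by Plotnikov and Toland \cite{PT} and Iooss, Plotnikov and Toland \cite{IPT} for gravity waves, and by Alazard and Baldi \cite{AB} for capillary-gravity waves. Solitary waves are localized, but they travel without change of shape, cf.\ the survey \cite{survey}. The obstacle to a localized oscillation is radiation. The nonlinearity generates all frequencies $k\omega$, and each of them lies in the continuous spectrum. For generic Klein--Gordon equations this mechanism destroys the small breathers which asymptotic theory predicts \cite{SK,GGSZ}. For quasilinear wave equations Groves and Schneider \cite{GS} obtained modulating pulses on long but finite intervals. For small water waves over a flat bottom and low Bond number, a Morawetz inequality was proved by Alazard, Ifrim and Tataru \cite{AIT}.

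\medskip

Localized oscillations of water have so far been found in linear theory, in model equations and numerically. Linear trapped modes exist near specially shaped bodies \cite{McI,HAS}. A periodic bottom reflects waves by Bragg resonance \cite{Mei}, and finitely many spectral gaps of the linear problem have been opened rigorously \cite{CGLS,LMS}. Ruban \cite{Ru} derived gap solitons over such a bottom from coupled-mode equations. In his simulations of gravity waves they survive for up to hundreds of periods, and he points out that the model omits the short waves which carry energy away. An exact solution has to retain all of these infinitely many waves.

\medskip

The principle of designing a medium in which every harmonic has a decaying solution is due to Blank, Chirilus-Bruckner, Lescarret and Schneider \cite{BCLS}, for a semilinear wave equation. Kohler and Reichel \cite{KR} applied it to a quasilinear equation whose nonlinearity acts at a single point. In place of spectral gaps we use a sum of slowly decaying ripples, as in the constructions of embedded eigenvalues by Naboko \cite{Na} and Simon \cite{Si}. The nonresonant ripples are removed by a corrector of Harris--Lutz type \cite{HL}.

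The main difficulty is that the nonlinearity in \eqref{ww} is nonlocal, is of top order and acts on the whole line. We work with functions that are holomorphic in a strip which narrows as $|x|$ grows. Integration along its sloping boundary recovers the lost derivative. This device is familiar from the Cauchy--Kovalevskaya theorem and from the theory of exponentially small splitting, cf.\ \cite{GGSZ}. It forces us to integrate every harmonic outward from $x=0$, so that we cannot prescribe the phase with which the harmonic reaches its ripples. We therefore solve the equations up to one counterterm per harmonic, in the manner of Moser \cite{Mo}, and then shift the ripples until all counterterms vanish. Theorem~\ref{none} rests on virial and Rellich identities of the kind found in \cite{BO,AZ}.

\medskip

In Section~\ref{setting} we introduce the function spaces and a family of bottoms. Section~\ref{linear} treats the linear problem for one harmonic. Theorems~\ref{general} and \ref{main} are proved in Section~\ref{nonlinear}, and Theorem~\ref{none} in Section~\ref{virial}. The Appendix contains the proofs of four technical lemmas.

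\section{Functional Setting and Choice of the Bottom}\label{setting}

We fix $g,\tau,\omega,\beta$ and a number $\kappa\in(0,\frac1{10}]$ with $1-2\kappa\ge\beta$. Let $L$ be a large parameter. From now on
\[
\delta\coloneqq L^{-\kappa},\qquad \lambda_k\coloneqq\max\{1,|k|^{2/3}\},\qquad L_k\coloneqq L\,e^{|k|^{3/4}},\qquad \xi_{-k}\coloneqq-\xi_k .
\]
The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ do not depend on $L$, on the indices $k,l$ or on the phases $\theta$ introduced below. Constants which may depend on $L$ are called $C_L$. We write $D=-i\partial_z$ and $f^*(z)=\overline{f(\bar z)}$. In estimates for functions of $z$ we put $x=\Re z$. A function is called \emph{symmetric} if $f(-z)=f(z)=f^*(z)$.

\begin{lemma}\label{disp}
For $k,l\ge1$, $l\ne k$, we have $\xi_k\asymp\lambda_k$ and $|\xi_k-\xi_l|\gtrsim\lambda_k^{-1/2}$. There is $0<c_0\le\min\{\frac1{25},\xi_1\}$ such that on $\Sigma\coloneqq\{\zeta\in\C:|\Im\zeta|\le c_0(1+|\Re\zeta|)\}$
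\[
|\Lambda(\zeta)-k^2\omega^2|\gtrsim|\zeta^2-\xi_k^2|(|\zeta|+\lambda_k),\qquad |\zeta^2+\xi_k^2|\gtrsim(|\zeta|+\lambda_k)^2,\qquad |g+\tau\zeta^2|\gtrsim(1+|\zeta|)^2 .
\]
\end{lemma}

Since $\frac23<\frac34$, it follows that for every fixed $C$
\begin{equation}\label{sum}
\sum_{l\ne0}e^{C|\xi_l|}L_l^{-\kappa}\lesssim\delta .
\end{equation}
With $d\coloneqq c_0/4$ we define the domain
\[
U\coloneqq\{z\in\C:|\Im z|<\sigma(\Re z)\},\qquad \sigma(x)\coloneqq d\bigl(4+\jx^{-1/2}\bigr).
\]
Thus $4d<\sigma\le5d$ and $|\sigma'(x)|=\frac d2\jx^{-3/2}$. We also use the subdomains $U^\pm\coloneqq U\cap\{\pm\Im z>-d\}$ and $U^0\coloneqq\{|\Im z|<3d\}$. The $k$-th harmonic is measured with the weight
\[
W_k(x)\coloneqq\exp\Bigl(\max\bigl\{|k|^{3/4},\log^+(|x|/L)\bigr\}^{10/9}\Bigr)=\max\bigl\{e^{|k|^{5/6}},W_0(x)\bigr\}.
\]
It equals $e^{|k|^{5/6}}$ for $|x|\le L_k$ and grows faster than every power of $|x|$. For large $L$,
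\begin{equation}\label{slow}
0\le(\log W_k)'(x)\le\tfrac14x^{\kappa-1}\le\tfrac d2\qquad\text{for }x>L_k .
\end{equation}
Hence each of the weights $w=\jx^aW_k$, $|a|\le3$, satisfies $w(x)\lesssim e^{d|x-y|}w(y)$. Moreover
\begin{equation}\label{product}
W_{k+l}\le W_kW_l\,W_0^{-1/6}.
\end{equation}
Indeed, if $A=\log W_k\ge B=\log W_l$, then $\log W_{k+l}\le(A^{6/5}+B^{6/5})^{5/6}\le A+\frac56B$, and $B\ge\log W_0$.

For $f$ holomorphic on $U$ let $\|f\|_w\coloneqq\sup_Uw(x)|f(z)|$. If this norm is finite, then $f|_\R$ is a Schwartz function. A function $m$ is called a \emph{bounded multiplier} if, for all weights $w$ as above and all such $f$, the function $m(D)(f|_\R)$ extends holomorphically to $U$ and $\|m(D)f\|_w\lesssim\|f\|_w$. For $\nu\in\R$ we denote divided differences by $m^\nu(\zeta)\coloneqq(m(\zeta)-m(\nu))/(\zeta-\nu)$, so that
\begin{equation}\label{division}
m(D)f=m(\nu)f+m^\nu(D)(D-\nu)f .
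\end{equation}

\begin{lemma}\label{mult}
Let $m$ be holomorphic near $\Sigma$.
\begin{itemize}
\item[(i)] If $\zeta m(\zeta)$ is bounded on $\Sigma$ and $\int_{\partial\Sigma}|m(\zeta)|\,|\zeta|^{-1}|d\zeta|\lesssim1$, then $m$ is a bounded multiplier.
\item[(ii)] If $|m|\lesssim1$ on $\Sigma$, then $|m^\nu|\lesssim1$ on $\Sigma$ and $m^\nu$ is a bounded multiplier, uniformly in $\nu\in\R$.
\item[(iii)] For $j\le2$ the functions $\tanh\zeta$, $\zeta^j/(g+\tau\zeta^2)$ and $(\zeta/\lambda_k)^jJ(\zeta)$, where $J(\zeta)\coloneqq2\xi_k^2/(\zeta^2+\xi_k^2)$, are bounded multipliers.
\end{itemize}
\end{lemma}

Let $k\ge1$ and abbreviate $\lambda=\lambda_k$, $\xi=\xi_k$. After a scaling, the $k$-th harmonic of the linearized equations over the flat bottom has the symbol
\[
M(\zeta)\coloneqq\begin{pmatrix}\lambda^{-2}(g+\tau\zeta^2)&-\omega\\-\omega&\lambda^{-1}\zeta\tanh\zeta\end{pmatrix},\qquad\det M(\zeta)=\lambda^{-3}\bigl(\Lambda(\zeta)-k^2\omega^2\bigr).
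\]
The adjugate of $M(\xi)$ is a symmetric matrix of rank one with positive entries $\asymp1$, and $\Lambda'(\xi)\asymp\lambda^2$. So $M^{-1}$ has the residue $\pm\lambda vv^T$ at $\pm\xi$, where $v=(v_1,v_2)^T$ satisfies $M(\pm\xi)v=0$ and $v_1,v_2\asymp1$. We put
\begin{equation}\label{defE}
E(\zeta)\coloneqq M(\zeta)^{-1}-\lambda J(\zeta)\Bigl(\frac1{\zeta-\xi}-\frac1{\zeta+\xi}\Bigr)vv^T,\qquad c_k\coloneqq2v_2^2\,\xi^2\tanh\xi\gtrsim1 .
\end{equation}

\begin{lemma}\label{elliptic}
$E$ is even, holomorphic and $O(1)$ on $\Sigma$. For $i=1,2$ the functions $(\zeta/\lambda)^jE_{1i}$, $j\le2$, and $(\zeta/\lambda)^jE_{2i}$, $j\le1$, are bounded multipliers.
\end{lemma}

Next we define the bottoms. They depend on a sequence of phases $\theta=(\theta_l)_{l\ge1}\in\Theta\coloneqq(\R/2\pi\Z)^\N$. For $|\Im z|\le3$ and $l\ge1$ let
\begin{gather*}
\varsigma(z)\coloneqq\frac1{1+e^{-z/2}},\qquad\gamma_l(z)\coloneqq\varsigma(z)\,(L_l^2+z^2)^{(\kappa-1)/2},\\
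P_l(z)\coloneqq-\frac1{c_l}\bigl(e^{2i\theta_l}\gamma_l(z)-e^{-2i\theta_l}\gamma_l(-z)\bigr),\qquad P_{-l}\coloneqq P_l^*,\\
p(z)\coloneqq\sum_{l\ne0}P_l(z)e^{2i\xi_lz},\qquad H(z)\coloneqq z+p(z).
\end{gather*}
We have $P_l(-z)=-P_{-l}(z)$, so $p$ is odd and $p^*=p$. Since $\varsigma$ is bounded and its derivatives decay exponentially,
\begin{equation}\label{Pbound}
|c_{|l|}P_l|\lesssim(L_l+|x|)^{\kappa-1}\le L_l^{-\kappa}\jx^{2\kappa-1},\qquad|P_l'|+|P_l''|\lesssim L_l^{-\kappa}\jx^{2\kappa-2}.
\end{equation}
By \eqref{sum} this gives $|p|+|p'|\lesssim\delta\jx^{2\kappa-1}$. In particular $H$ is injective. The bottom is the curve $\Im H=-1$. It is the graph of $-1+b$, where
\[
b(z)=\tfrac i2\bigl[p(z-i+ib(z))-p(z+i-ib(z))\bigr].
\]
By the contraction principle this equation has a unique small solution on $|\Im z|<\frac12$. The solution is holomorphic and symmetric, and
\begin{equation}\label{bbound}
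|b(z)|\lesssim\delta\jx^{-\beta}.
\end{equation}

We shall see in Section~\ref{nonlinear} that the Dirichlet--Neumann operator of the fluid at rest is $D\tanh D+R$, where
\begin{equation}\label{defR}
\begin{gathered}
(R\mu)(z)\coloneqq\int_\R i\partial_zB(z,y)\,\mu(y)\,dy,\\
B(z,y)\coloneqq S\bigl(H(z)-H(y)\bigr)H'(y)-S(z-y),\qquad S(s)\coloneqq\frac1{2i\sinh(\pi s/2)} .
\end{gathered}
\end{equation}
The operator $R$ maps symmetric functions to symmetric functions. Its action on a slowly modulated plane wave is described by the coefficients
\[
r_l(\nu)\coloneqq i\nu(\nu+2\xi_l)\bigl(\tanh\nu-\tanh(\nu+2\xi_l)\bigr).
\]

\begin{lemma}\label{Rlemma}
For $\nu\in\R$ we have $|r_l(\nu)|\lesssim e^{4|\xi_l|-|\nu|}$. If $w,\tilde w$ are weights as above and $a$ is holomorphic on $U$, then on $U$, uniformly in $\nu$,
\begin{align}
|Ra|&\lesssim\delta\jx^{2\kappa-1}\frac{\|a\|_w}{w},\label{R1}\\
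\Bigl|Ra-\sum_{l\ne0}r_l(\nu)P_le^{2i\xi_lz}a\Bigr|&\lesssim\delta\jx^{4\kappa-2}\frac{\|a\|_w}{w}+\delta\jx^{2\kappa-1}\frac{\|(D-\nu)a\|_{\tilde w}}{\tilde w}.\label{R2}
\end{align}
\end{lemma}

\section{The Linear Problem for a Single Harmonic}\label{linear}

In this section $k\ge1$ is fixed and $W=W_k$. With $\mathbf e_2=(0,1)^T$ we consider the operator
\[
\mathcal L_k\coloneqq M(D)+\lambda^{-1}\mathbf e_2\mathbf e_2^T R
\]
on pairs of symmetric holomorphic functions on $U$. Sources and solutions are measured by
\[
\|f\|_{Y_k}\coloneqq\|f\|_{\jx^{3/2}W},\qquad\|u\|_{X_k}\coloneqq\sum_{j\le2}\lambda^{-j}\|\partial^ju_1\|_{\jx^{-\kappa}W}+\sum_{j\le1}\lambda^{-j}\|\partial^ju_2\|_{\jx^{-\kappa}W}.
\]
The next result inverts $\mathcal L_k$ up to a small error and one counterterm. Its estimates are uniform in $k$, so no derivative is lost.

\begin{prop}\label{parametrix}
Let $L$ be large and $\theta\in\Theta$. There are a pair $\varphi_k$ of Schwartz functions and a real-linear map $(f,\alpha)\mapsto(u,e,\Gamma)$, defined for symmetric $f$ with $\|f\|_{Y_k}<\infty$ and $\alpha\in\R$, such that $u$ and $e$ are symmetric, $\Gamma\in\R$, and
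\begin{itemize}
\item[(i)] $\mathcal L_ku=f+e+\Gamma\varphi_k$ on $\R$,
\item[(ii)] $\|u\|_{X_k}+\delta^{-1}\|e\|_{Y_k}\lesssim\|f\|_{Y_k}+W(0)|\alpha|$,
\item[(iii)] $|u(x)-2\alpha e^{-5d\xi}\cos(\xi x)\,v|\lesssim\|f\|_{Y_k}+\delta|\alpha|$ for real $|x|\le L^{1/4}$,
\item[(iv)] replacing $\theta_l$ by $\theta_l+\pi$ leaves $u$ and $e$ unchanged, reverses the sign of $\Gamma$ if $l=k$, and leaves $\Gamma$ unchanged if $l\ne k$.
\end{itemize}
\end{prop}

\begin{proof}
The construction will be linear, so we may assume $\|f\|_{Y_k}+W(0)|\alpha|=1$. The symmetric function $F\coloneqq\lambda\,v^TJ(D)f$ satisfies, by Lemma~\ref{mult},
\begin{equation}\label{Fbound}
|F|+\lambda^{-1}|F'|\lesssim\lambda\jx^{-3/2}W^{-1}.
\end{equation}
In particular $F$ extends continuously to $\overline U$.

\medskip
\emph{Step 1: The wave over a flat bottom.} Let $z_*=-5di$ be the lowest point of $\overline U$ and
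\[
a^0(z)\coloneqq\alpha e^{i\xi(z-z_*)}+i\int_{z_*}^ze^{i\xi(z-y)}F(y)\,dy .
\]
Then $(D-\xi)a^0=F$. Since $F$ is real on the imaginary axis, $a^0(0)$ is real. To estimate $a^0(z)$ we integrate along the lower boundary of $U$ to $x-i\sigma(x)$ and then vertically to $z$. The imaginary part increases along this path. Using $\langle y\rangle^{-3/2}\asymp|\sigma'(y)|$ we obtain
\begin{equation}\label{free}
|a^0(z)|\lesssim|\alpha|+\frac\lambda{W(0)}\Bigl(\int_0^{|x|}e^{-\xi(\sigma(y)-\sigma(x))}|\sigma'(y)|\,dy+\int_0^\infty e^{-\xi s}\,ds\Bigr)\le|\alpha|+\frac{2\lambda}{\xi W(0)}\lesssim\frac1{W(0)} .
\end{equation}

\medskip
\emph{Step 2: Bragg reflection.} Let
\[
\ell\coloneqq L_k^{1/2},\qquad n(z)\coloneqq\ell^{-1}\varsigma(z)e^{-z^2/\ell^2},\qquad q(z)\coloneqq i\bigl(e^{i\theta_k}n(z)+e^{-i\theta_k}n(-z)\bigr).
\]
We claim that there is exactly one pair $(A,\Gamma)$ with $\Gamma\in\R$ and $WA$ bounded which solves
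\begin{equation}\label{ode}
A'=c_kP_k\bar A+ie^{-i\xi x}F+\Gamma q\quad\text{on }[0,\infty),\qquad A(0)=a^0(0),
\end{equation}
and that
\begin{equation}\label{Abound}
\sup_{x\ge0}W|A|+W(0)|\Gamma|\lesssim\lambda .
\end{equation}
With $A=e^{i\theta_k}(A_1+iA_2)$ the equation becomes the real system
\[
A_1'=-\gamma_kA_1+G_1,\qquad A_2'=\gamma_kA_2+\Gamma n+G_2,
\]
where
\begin{equation}\label{defG}
G=G_1+iG_2=e^{-i\theta_k}\bigl(ie^{-i\xi x}F+e^{-2i\theta_k}\gamma_k(-x)\bar A+i\Gamma e^{-i\theta_k}n(-x)\bigr).
\end{equation}
We first regard $G$ as given. Since $I(x)\coloneqq\int_0^x\gamma_k\to\infty$, the bounded solutions are
\[
A_1(x)=e^{-I(x)}A_1(0)+\int_0^xe^{I(y)-I(x)}G_1\,dy,\qquad A_2(x)=-\int_x^\infty e^{I(x)-I(y)}(G_2+\Gamma n)\,dy,
\]
and the prescribed value of $A_2(0)$ determines $\Gamma$. For $x\ge L_k$ we have $\gamma_k(x)\ge\frac14x^{\kappa-1}$. So by \eqref{slow} the function $W$ is nondecreasing and $We^{-I}$ is nonincreasing. Together with $\gamma_k\le1/\ell$ this gives $\int_0^\infty e^{-I}n\gtrsim1$ and $\int_0^\infty Wn\lesssim W(0)$. Hence
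\[
\sup_{x\ge0}W|A|+W(0)|\Gamma|\lesssim W(0)|A(0)|+\int_0^\infty W|G|\,dx .
\]
The last two terms of \eqref{defG} contribute at most $C\ell^{-1}$ times the left-hand side, because $\varsigma(-x)\le e^{-x/2}$. The claim now follows from a Neumann series, \eqref{Fbound} and \eqref{free}.

We extend $A$ by $A(-x)=\overline{A(x)}$. Since $A(0)$ is real, $P_k(-x)=-\overline{P_k(x)}$ and $q(-x)=-\overline{q(x)}$, equation \eqref{ode} then holds on $\R$. The pair $(A,\bar A)$ solves a linear system whose coefficients are holomorphic on the simply connected domain $U$, so $A$ extends holomorphically to $U$. Put
\[
a_+\coloneqq e^{i\xi z}A,\qquad a_-\coloneqq a_+^*=a_+(-\,\cdot),\qquad a_{l,\pm}\coloneqq P_le^{2i\xi_lz}a_\pm,\qquad q_+\coloneqq-ie^{i\xi z}q,\qquad q_-\coloneqq-q_+^* .
\]
Then \eqref{ode} and its conjugate read
\begin{equation}\label{apm}
(D\mp\xi)a_\pm=\pm F+h_\pm,\qquad h_\pm\coloneqq-ic_k\,a_{\pm k,\mp}+\Gamma q_\pm .
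\end{equation}
If $\theta_k$ is replaced by $\theta_k+\pi$, then $P_k$ is unchanged and $q$ changes sign. By uniqueness $A$ is unchanged and $\Gamma$ changes sign. The other phases do not occur in \eqref{ode}.

\medskip
\emph{Step 3: Estimates for $a_\pm$.} Gronwall's inequality on vertical segments and \eqref{Abound} give $|A|\lesssim\lambda e^{5d\xi}W^{-1}$ on $U$. As $10d\le\frac1{10}$, we obtain the rough bound $|a_\pm|\lesssim e^\xi W^{-1}$. From $W(x)\le W(0)e^{|x|/\ell}$ we get $|\Gamma|(|q|+|q'|)\lesssim\lambda(\ell+|x|)^{-1}W^{-1}$. By \eqref{Pbound}, and by \eqref{apm} for the derivative of $a_\pm$, it follows that
\begin{equation}\label{hbound}
|h_\pm|+|h_\pm'|\lesssim e^{2\xi}(\ell+|x|)^{\kappa-1}W^{-1}.
\end{equation}
We now remove the exponential factors, using $e^{3\xi}\lesssim\ell^{\kappa/2}$. The function $a_+-a^0$ vanishes at $0$ and satisfies $(D-\xi)(a_+-a^0)=h_+$. We integrate along the real axis and then vertically. For $|x|\le\ell^{1/2}$, where $W=W(0)$, this yields
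\begin{equation}\label{near}
|a_+-a^0|\lesssim e^{3\xi}\ell^{\kappa-1/2}W^{-1}\lesssim\ell^{-1/4}W^{-1}\le\delta W^{-1}.
\end{equation}
By \eqref{free} we thus have $|a_\pm|\lesssim W^{-1}$ for $|x|\le\ell^{1/2}$. For $|x|\ge\ell^{1/2}$ we use the rough bound and $e^\xi\lesssim|x|^\kappa$. With \eqref{apm}, \eqref{Fbound} and \eqref{hbound} we conclude that on $U$
\begin{equation}\label{abound}
|\partial^ja_\pm|\lesssim\lambda^j\jx^\kappa W^{-1}\quad(j\le2),\qquad|\partial^j(D\mp\xi)a_\pm|\lesssim\lambda^{1+j}\jx^{2\kappa-1}W^{-1}\quad(j\le1).
\end{equation}
The function $a_{l,\pm}$ oscillates with the wave number $\nu_{l,\pm}\coloneqq2\xi_l\pm\xi$. More precisely, \eqref{Pbound} and \eqref{abound} give
\begin{equation}\label{albound}
\begin{aligned}
|\partial^ja_{l,\pm}|&\lesssim\lambda^2e^{|\xi_l|}L_l^{-\kappa}\jx^{3\kappa-1}W^{-1}&&(j\le2),\\
|\partial^j(D-\nu_{l,\pm})a_{l,\pm}|&\lesssim\lambda^2e^{|\xi_l|}L_l^{-\kappa}\jx^{4\kappa-2}W^{-1}&&(j\le1).
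\end{aligned}
\end{equation}

\medskip
\emph{Step 4: Definition of $u$.} We have $\nu_{l,\pm}^2-\xi^2=4\xi_l(\xi_l\pm\xi)$. This vanishes for the two \emph{resonant} pairs $(k,-)$ and $(-k,+)$. For all other pairs its modulus is $\gtrsim\lambda^{-1/2}$ by Lemma~\ref{disp}. Let $N_{l,\pm}\coloneqq E(\xi)$ for the resonant pairs and $N_{l,\pm}\coloneqq M(\nu_{l,\pm})^{-1}$ otherwise. By \eqref{defE} and Lemma~\ref{elliptic}, $|N_{l,\pm}|\lesssim\lambda^3$. We define
\[
u\coloneqq E(D)f+(a_++a_-)v+u^c,\qquad u^c\coloneqq-\frac{v_2}\lambda\sum_{l\ne0}\sum_\pm r_l(\pm\xi)\,a_{l,\pm}\,N_{l,\pm}\mathbf e_2 .
\]
This function is symmetric, because $r_{-l}(-\nu)=-r_l(\nu)=\overline{r_l(\nu)}$ and $a_{-l,\mp}=a_{l,\pm}^*=-a_{l,\pm}(-\,\cdot)$. The factor $e^{-\xi}$ in the bound for $r_l(\pm\xi)$ absorbs every power of $\lambda$. So \eqref{albound} and \eqref{sum} give
\begin{equation}\label{uc}
|\partial^ju^c|\lesssim\delta\jx^{3\kappa-1}W^{-1}\qquad(j\le2).
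\end{equation}
Together with Lemma~\ref{elliptic} and \eqref{abound} this proves $\|u\|_{X_k}\lesssim1$. To obtain (iii) we treat the cases $f=0$ and $\alpha=0$ separately and use \eqref{free}, \eqref{near}, \eqref{uc} and $\ell^{1/2}\ge L^{1/4}$.

\medskip
\emph{Step 5: The error.} We write $\approx$ if the difference of the two sides extends holomorphically to $U$ with $Y_k$-norm $\lesssim\delta$. Note that $5\kappa-2\le-\frac32$. Let
\[
Q_\pm(\zeta)\coloneqq\frac{M(\zeta)v}{\zeta\mp\xi}=M^{\pm\xi}(\zeta)v,\qquad\varphi_k\coloneqq Q_+(D)q_++Q_-(D)q_- .
\]
Since $Q_-(\zeta)=-Q_+(-\zeta)$, the function $\varphi_k$ is real and even. Multiplying \eqref{defE} by $M$, and using $J(\pm\xi)=1$ and $Q_\mp(\pm\xi)=0$, we find
\begin{equation}\label{ME}
ME=\mathrm{Id}-\lambda J\,(Q_+-Q_-)v^T,\qquad M(\xi)E(\xi)=\mathrm{Id}\mp\lambda Q_\pm(\pm\xi)v^T .
\end{equation}
The first identity and \eqref{apm} give
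\[
M(D)\bigl[E(D)f+(a_++a_-)v\bigr]=f+\Gamma\varphi_k-ic_k\sum_\pm Q_\pm(D)a_{\pm k,\mp}.
\]
The divided difference of $M$ is
\[
M^\nu(\zeta)=\operatorname{diag}\bigl(\tau\lambda^{-2}(\zeta+\nu),\ \lambda^{-1}(\tanh\zeta+\nu\,(\tanh)^\nu(\zeta))\bigr).
\]
By Lemma~\ref{mult} we have $\|M^\nu(D)h\|_w\lesssim(1+|\nu|)\|h\|_w+\|h'\|_w$, and $(Q_\pm)^{\pm\xi}$ is a bounded multiplier. Hence \eqref{division}, \eqref{albound} and \eqref{sum} allow us to replace $D$ by $\nu_{l,\pm}$ in front of $a_{l,\pm}$:
\begin{align*}
M(D)\bigl[E(D)f+(a_++a_-)v\bigr]&\approx f+\Gamma\varphi_k-ic_k\sum_\pm a_{\pm k,\mp}\,Q_\pm(\pm\xi),\\
M(D)u^c&\approx-\frac{v_2}\lambda\sum_{l,\pm}r_l(\pm\xi)\,a_{l,\pm}\,M(\nu_{l,\pm})N_{l,\pm}\mathbf e_2 .
\end{align*}
Finally we apply \eqref{R1} to $E(D)f$ and $u^c$, and \eqref{R2} with \eqref{abound} to $a_\pm$. This gives
\[
\lambda^{-1}(Ru_2)\,\mathbf e_2\approx\frac{v_2}\lambda\sum_{l,\pm}r_l(\pm\xi)\,a_{l,\pm}\,\mathbf e_2 .
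\]
We add the three relations. The nonresonant terms cancel, and the second identity in \eqref{ME} leaves
\[
\mathcal L_ku\approx f+\Gamma\varphi_k+\sum_\pm\bigl(-ic_k\pm v_2^2\,r_{\pm k}(\mp\xi)\bigr)a_{\pm k,\mp}\,Q_\pm(\pm\xi).
\]
The last sum is zero, because $r_{\pm k}(\mp\xi)=\pm2i\xi^2\tanh\xi$ and $c_k=2v_2^2\xi^2\tanh\xi$. So $e\coloneqq\mathcal L_ku-f-\Gamma\varphi_k$ satisfies (i) and (ii). Property (iv) follows from the end of Step~2, since all $P_l$ and the product $\Gamma\varphi_k$ are $\pi$-periodic in each phase.
\end{proof}

For $k=0$ there is only one scalar equation. We set $\mathcal L_0\coloneqq g+\tau D^2$, $u\coloneqq\mathcal L_0^{-1}f$ and $e=\Gamma\varphi_0=0$. By Lemma~\ref{mult}, $\sum_{j\le2}\|\partial^ju\|_{Y_0}\lesssim\|f\|_{Y_0}$.

\section{Fixed Point Approach and Proof of Theorem~\ref{general}}\label{nonlinear}

For $u(z,t)=\sum_{k\in\Z}\hat u_k(z)e^{ik\omega t}$ with holomorphic coefficients and $s\in[0,2]$ let
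\[
\|u\|_{X^s}\coloneqq\sum_k\lambda_k^s\|\hat u_k\|_{\jx^{-\kappa}W_k},\qquad\|u\|_{Y^s}\coloneqq\sum_k\lambda_k^s\|\hat u_k\|_{\jx^{3/2}W_k}.
\]
We use the same spaces over $U^\pm$ and $U^0$. By \eqref{product} and $\lambda_{k+l}\le2\lambda_k\lambda_l$,
\begin{equation}\label{algebra}
\|u\tilde u\|_{X^s}\le\|u\tilde u\|_{Y^s}\le C_L\|u\|_{X^s}\|\tilde u\|_{X^s},\qquad\sup|u|\le C_L\|u\|_{X^0}.
\end{equation}
Moreover $\partial_t$ maps $Y^{3/2}$ boundedly into $Y^0$. Our unknowns are $\eta$ and a density $\mu$ which generates the potential. We write
\[
\eta=\sum_{k\ge0}\lambda_k^{-2}u_{k,1}\cos k\omega t,\qquad\mu=-\sum_{k\ge1}\lambda_k^{-3/2}u_{k,2}\sin k\omega t
\]
with symmetric $u_k$, and denote by $\mathcal X$ the space of such pairs with the norm $\sum_k\|u_k\|_{X_k}$. Thus $\partial_z^j\eta\in X^{2-j}$ for $j\le2$ and $\partial_z^j\mu\in X^{3/2-j}$ for $j\le1$. Similarly $\mathcal Y\subset Y^0\times Y^{1/2}$ is the space of pairs
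\[
f=\Bigl(\sum_{k\ge0}f_{k,1}\cos k\omega t,\ \sum_{k\ge1}\lambda_k^{-1/2}f_{k,2}\sin k\omega t\Bigr)
\]
with symmetric $f_k$ and the norm $\sum_k\|f_k\|_{Y_k}$. We call $u_k$ and $f_k$ the $k$-th coefficients.

We represent the flow by a layer potential and its mirror image in the bottom. Let
\[
K_\pm(s)\coloneqq\tfrac12S(s)\Bigl(1\mp i\tanh\frac{\pi(s+i)}4\Bigr).
\]
In the strip $-3<\Im s<1$ the only pole of $K_+$ is $0$, with residue $1/(\pi i)$, and the only pole of $K_-$ is $-2i$. Both functions decay like $e^{-\pi|\Re s|/2}$, and
\begin{equation}\label{Ksym}
K_++K_-=S,\qquad K_+^*(s+2i)=K_-(s),\qquad K_\pm^*(s)=K_\pm(-s).
\end{equation}
Let $(\eta,\mu)\in\mathcal X$ be small and $t\in\R$. We put $Z_\pm(y)\coloneqq H(y\pm i\eta(y,t))$, identify $\R^2$ with $\C$, and define
\begin{equation}\label{chi}
\chi(\mathsf z,t)\coloneqq\sum_\pm\int_\R K_\pm\bigl(H(\mathsf z)-Z_\pm(y)\bigr)Z_\pm'(y)\,\mu(y,t)\,dy,\qquad\mathsf z\in\Omega(t).
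\end{equation}
This function is holomorphic in $\mathsf z$, also in a neighbourhood of the bottom. On the bottom $\overline{H(\mathsf z)}=H(\mathsf z)+2i$, so by \eqref{Ksym} the two terms are conjugate and $\Im\chi=0$. Hence $\phi\coloneqq\Re\chi$ satisfies the first two equations of \eqref{ww}.

The map $y\mapsto y+i\eta(y,t)$ is $C^1$-close to the identity on $U^0$ and takes $\R$ onto the free surface. So we may move the contour in \eqref{chi} to $\R+2di$, and $\chi$ extends holomorphically to a fixed distance above the surface. Let $\psi+i\vartheta$ be its trace $\chi(x+i\eta(x,t),t)$. By the Cauchy--Riemann equations $\phi_y-\eta_x\phi_x=-\vartheta_x$ on the surface. By the chain rule the last two equations of \eqref{ww} are therefore equivalent to $\mathcal F_\theta(\eta,\mu)=0$, where
\[
\mathcal F_\theta(\eta,\mu)\coloneqq\Bigl(\psi_t+g\eta+\frac{\psi_x^2}2-\frac{(\eta_x\psi_x-\vartheta_x)^2}{2(1+\eta_x^2)}-\frac{\tau\eta_{xx}}{(1+\eta_x^2)^{3/2}},\ \ \eta_t+\vartheta_x\Bigr).
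\]

\begin{lemma}\label{Nlemma}
Let $L$ be large. There is $C_L$ such that for all $\theta\in\Theta$ and $u=(\eta,\mu)$ with $\|u\|_{\mathcal X}\le1/C_L$, the $k$-th coefficient of $\mathcal F_\theta(u)$ is $\mathcal L_ku_k+\mathcal N_\theta(u)_k$. Here $\mathcal N_\theta$ maps this ball into $\mathcal Y$, $\mathcal N_\theta(0)=0$, and
\[
\|\mathcal N_\theta(u)-\mathcal N_\theta(\tilde u)\|_{\mathcal Y}\le C_L\bigl(\|u\|_{\mathcal X}+\|\tilde u\|_{\mathcal X}\bigr)\|u-\tilde u\|_{\mathcal X}.
\]
\end{lemma}

\begin{proof}
Let $\Phi(z,y)\coloneqq\sum_\pm K_\pm(Z_+(z)-Z_\pm(y))Z_\pm'(y)\mu(y)$. The trace $\chi_0=\psi+i\vartheta$ extends holomorphically to $U$ by
\begin{equation}\label{trace}
\chi_0(z)=\int_\R\Phi(z,z+s+2di)\,ds\ \text{ on }U^-,\qquad\chi_0(z)=2\mu(z)+\int_\R\Phi(z,z+s-2di)\,ds\ \text{ on }U^+.
\end{equation}
The two formulas agree on $U^+\cap U^-$, since the only pole between the contours is $y=z$, with residue $-\mu(z)/(\pi i)$.

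In both integrals the point $y=z+s\pm2di$ lies in $U^0$. If $|\eta(z)|,|\eta(y)|\le d/4$ and $L$ is large, then the imaginary parts of the arguments of $K_\pm$ have modulus between $d$ and $3d$. By Cauchy's estimates in the two variables $\eta(z),\eta(y)$, the integrand is a series
\[
\sum_{i,j\ge0}\ \sum_{m=0,1}c_{ijm}(z,s)\,\eta(z)^i\,\bigl(\eta^j\eta_x^m\mu\bigr)(z+s\pm2di),\qquad|c_{ijm}|+|\partial_zc_{ijm}|\lesssim(4/d)^{i+j}e^{-|s|},
\]
where the $c_{ijm}$ are holomorphic in $z$ and independent of $t$. Again by Cauchy's estimates, $\eta$, $\mu$ and their first two derivatives belong to $X^{3/2}(U^0)$. The translation by $s\pm2di$ has norm $\lesssim e^{d|s|}$ from $X^{3/2}(U^0)$ to $X^{3/2}(U^\mp)$, and likewise for $Y^{3/2}$. Each term contains only one translation. So \eqref{algebra} shows that $\chi_0$ is a convergent sum of multilinear maps of $(\eta,\mu)$ with geometrically bounded norms. The linear term takes values in $X^{3/2}$ and all others in $Y^{3/2}$. A $z$-derivative falls on $c_{ijm}$, on the translated factor, on $\eta(z)$ or on $2\mu(z)$. Since $\eta_z,\mu_z\in X^{1/2}(U)$, the same statement holds for $\partial_z\chi_0$ with $X^{1/2}$ and $Y^{1/2}$. It carries over to $\psi=\frac12(\chi_0+\chi_0^*)$ and $\vartheta=\frac1{2i}(\chi_0-\chi_0^*)$.

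Expanding the denominators in $\mathcal F_\theta$ and using \eqref{algebra} once more, we see that the terms of degree at least two form a convergent series $\mathcal N_\theta$ with values in $Y^0\times Y^{1/2}$. This gives the Lipschitz estimate. By \eqref{Ksym} we have $\chi(-\bar{\mathsf z},t)=\overline{\chi(\mathsf z,t)}$, and $\chi$ is odd in $t$. So $\mathcal N_\theta$ has the parities required in $\mathcal Y$.

To find the linear part of $\chi_0$ we set $\eta=0$. By $K_++K_-=S$, \eqref{defR} and formula \eqref{tanh} in the Appendix it is
\[
(1-\tanh D)\mu+\int_\R B(\cdot,y)\mu(y)\,dy .
\]
On the real axis $\tanh(D)\mu$ and $B$ are purely imaginary. Hence $\psi=\mu$ and $-\vartheta_x=(D\tanh D+R)\mu$ at the linear level. The linear part of $\mathcal F_\theta$ is therefore $\bigl(\mu_t+(g+\tau D^2)\eta,\ \eta_t-(D\tanh D+R)\mu\bigr)$. Since $k=\lambda_k^{3/2}$ for $k\ge1$, its $k$-th coefficient is $\mathcal L_ku_k$.
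\end{proof}

The counterterms will be removed by the Borsuk--Ulam theorem for products of circles. It is well known, and we include the short argument for the version we need.

\begin{lemma}\label{borsuk}
Let $\Gamma_k\colon\Theta\to\R$, $k\ge1$, be continuous in the product topology. Assume that $\Gamma_k$ is $\pi$-antiperiodic in $\theta_k$ and $\pi$-periodic in every other variable. Then the functions $\Gamma_k$ have a common zero.
\end{lemma}

\begin{proof}
Fix $m\in\N$ and put $\theta_l=0$ for $l>m$. Then $(\Gamma_1,\dots,\Gamma_m)$ is a section of a vector bundle over $(\R/\pi\Z)^m$, namely the direct sum of the M\"obius bundles of the $m$ factors. By the Whitney product formula its top Stiefel--Whitney class is the product of the $m$ standard generators of $H^1((\R/\pi\Z)^m;\Z_2)$, which is not zero. A bundle with a nowhere vanishing section has top class zero \cite[\S4]{MS}. So the compact sets $\{\Gamma_1=\dots=\Gamma_m=0\}\subset\Theta$ are nonempty. They decrease with $m$ and therefore have a common point.
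\end{proof}

\begin{proof}[Proof of Theorem~\ref{general}]
Constants may now also depend on $\alpha_1,\dots,\alpha_n$. Since $\delta=L^{-\kappa}$ is arbitrarily small and $L^{1/4}\ge1/\delta$, it suffices to prove (i) and (iii) with $C\delta$ on the right-hand sides.

\medskip
\emph{Step 1: Solution up to counterterms.} Let $f\in\mathcal Y$. We apply Proposition~\ref{parametrix} to each coefficient $f_k$, with $\alpha=\eps\alpha_k\lambda_k^2e^{5d\xi_k}/(2v_1)$ for $1\le k\le n$, where $v$ belongs to the index $k$, and with $\alpha=0$ for $k>n$. The coefficient $f_0$ is treated as at the end of Section~\ref{linear}. This defines affine maps $u_\theta\colon\mathcal Y\to\mathcal X$ and $e_\theta\colon\mathcal Y\to\mathcal Y$ and numbers $\Gamma_k(\theta,f)$. The linear parts of $u_\theta$ and $\delta^{-1}e_\theta$ have norm $\lesssim1$, and their values at $0$ have norm $\lesssim\eps$. By Lemma~\ref{Nlemma} the system
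\begin{equation}\label{modified}
\mathcal F_\theta(u_\theta(f))_k=\Gamma_k(\theta,f)\,\varphi_k\quad\text{on }\R\qquad(k\ge0)
\end{equation}
is equivalent to
\[
f=-e_\theta(f)-\mathcal N_\theta(u_\theta(f)).
\]
On the ball $\|f\|_{\mathcal Y}\le\eps$ the right-hand side has norm at most $C\delta\eps+C_L\eps^2$ and Lipschitz constant at most $C\delta+C_L\eps$. We fix $L$ large and then take $\eps$ small. For every $\theta\in\Theta$ there is then a unique solution $f_\theta$ in this ball, and $\|f_\theta\|_{\mathcal Y}\lesssim\delta\eps$.

\medskip
\emph{Step 2: Continuity in $\theta$.} Let $\theta^j\to\theta$ in the compact metrizable space $\Theta$. By Montel's theorem we may pass to a subsequence along which every coefficient of $f_{\theta^j}$ converges locally uniformly on $U$. By Fatou's lemma the limit $f$ satisfies $\|f\|_{\mathcal Y}\le\eps$. By \eqref{Pbound} and \eqref{sum} the functions $p$ and $p'$ converge uniformly. All integrals and series in the proof of Proposition~\ref{parametrix}, including the Neumann series, are dominated independently of $j$. Hence $\Gamma_k(\theta^j,f_{\theta^j})\to\Gamma_k(\theta,f)$, and every coefficient of $u_{\theta^j}(f_{\theta^j})$ converges locally uniformly to that of $u_\theta(f)$.

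Since $W_k\ge e^{|k|^{5/6}}$, the tails of the Fourier series are uniformly small on compact sets. So $\eta$, $\mu$ and all their derivatives converge locally uniformly, and by \eqref{trace} we can pass to the limit in \eqref{modified}. Uniqueness gives $f=f_\theta$. Every subsequence has such a further subsequence, so $\Gamma_k(\theta)\coloneqq\Gamma_k(\theta,f_\theta)$ is continuous on $\Theta$.

\medskip
\emph{Step 3: Choice of the phases.} The maps $u_\theta$, $e_\theta$ and $\mathcal N_\theta$ are $\pi$-periodic in each phase, and by uniqueness so is $f_\theta$. By Proposition~\ref{parametrix}(iv) the functions $\Gamma_k(\theta)$ satisfy the assumptions of Lemma~\ref{borsuk}. Let $\theta$ be a common zero and $(\eta,\mu)=u_\theta(f_\theta)$. Then \eqref{modified} says that $\mathcal F_\theta(\eta,\mu)=0$. So $\eta$ and $\phi=\Re\chi$ solve \eqref{ww} over the bottom $b$ which belongs to $\theta$.

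Property (i) is \eqref{bbound}. We have $\|(\eta,\mu)\|_{\mathcal X}\lesssim\eps$ and $W_k\ge e^{|k|^{5/6}/2}W_0^{1/2}$. Hence all derivatives of $\eta$ and $\mu$ are bounded on $U^0\times\R$ by constant multiples of $\eps\jx^{-N}$, for every $N$. This proves (ii). The kernels in \eqref{chi}, with the contour $\R+2di$, decay exponentially, so $\chi$ and its derivatives decay in the same way on $\overline{\Omega(t)}$. Property (iii) follows by summing Proposition~\ref{parametrix}(iii) over $k$ and using $\|f_\theta\|_{\mathcal Y}\lesssim\delta\eps$. For large $L$ it implies $\eta\not\equiv0$, so that $(\eta,\phi)$ is a breather.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
We apply Theorem~\ref{general} with $n=1$, $\alpha_1=1$ and a smaller value of $\delta$. The bound for $b'$ follows from (i) and Cauchy's estimate, and the bound for $\eta$ from (ii) with $\eps$ small. By (iii) the first Fourier coefficient of $\eta(0,\cdot)$ is not zero, so the minimal period is $2\pi/\omega$.
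\end{proof}

\section{Nonexistence for Faster Decaying Bottoms}\label{virial}

Here we prove Theorem~\ref{none}. The argument is independent of the previous sections.

\begin{proof}[Proof of Theorem~\ref{none}]
Suppose that $(\eta,\phi)$ is such a breather. Put $u=(u_1,u_2)=\nabla\phi$ and $Q=-\phi_t-\frac12|u|^2$. We write $\int_\Omega$ for the integral over the fluid, and $\int_s$, $\int_b$ for the $dx$-integrals along the surface and the bottom. All three are averaged over one period. Let $I_j=\frac12\int_\Omega u_j^2$ and $\varrho=(1+\eta_x^2)^{-1/2}$.

For each $x$ the function $\int_{-1+b}^\eta\phi\,dy$ is periodic in $t$. With Green's formula this gives $-\int_\Omega\phi_t=\int_s\phi\,\eta_t=\int_\Omega|u|^2$, and hence $\int_\Omega Q=I_1+I_2$. On the surface $Q=g\eta-\tau\varrho^3\eta_{xx}$. On the bottom $Q$ has the same time average as $-\frac12|u|^2$. For a time-independent linear vector field $X$, the equation $u_t+(u\cdot\nabla)u+\nabla Q=0$ and the transport theorem give
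\[
\frac d{dt}\int_{\Omega(t)}u\cdot X=\int_{\Omega(t)}\bigl(u\cdot(u\cdot\nabla)X+Q\operatorname{div}X\bigr)-\int_{\partial\Omega(t)}Q\,X\cdot\mathbf n ,
\]
where $\mathbf n$ is the outer normal. We take $X=(x,0)$ and $X=(0,y)$, average in time and integrate by parts on the surface:
\begin{align}
0&=3I_1+I_2-\frac g2\int_s\eta^2+\tau\int_s(1-\varrho)+\frac12\int_bxb'|u|^2,\label{v1}\\
0&=I_1+3I_2-g\int_s\eta^2-\tau\int_s\varrho\,\eta_x^2+\frac12\int_b(1-b)|u|^2.\label{v2}
\end{align}
Next let $X=(0,y-\eta)$. Since $\phi$ is harmonic, $\operatorname{div}\bigl(2(u\cdot X)u-|u|^2X\bigr)=u_2^2-u_1^2-2\eta_xu_1u_2$. The field $X$ vanishes on the surface and $u$ is tangent to the bottom. Therefore
\begin{equation}\label{v3}
I_1-I_2=\frac12\int_b(1-b+\eta)|u|^2-\int_\Omega\eta_xu_1u_2 .
\end{equation}
We subtract \eqref{v2} from twice \eqref{v1}, write $5I_1-I_2=3(I_1-I_2)+2(I_1+I_2)$ and insert \eqref{v3}. The result is
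\[
0=\int_\Omega\bigl(|u|^2-3\eta_xu_1u_2\bigr)+\int_b\Bigl(1-b+xb'+\frac32\eta\Bigr)|u|^2+\tau\int_s\bigl(2(1-\varrho)+\varrho\,\eta_x^2\bigr).
\]
Under our assumptions all three integrands are nonnegative. Hence $\eta_x\equiv0$, and since $\eta$ decays, $\eta\equiv0$. This contradicts Definition~\ref{breather}.
\end{proof}

\section{Appendix}

\subsection{Details on the dispersion relation}

\begin{proof}[Proof of Lemma~\ref{disp}]
For real $s\ge\xi_1/2$ we have $\Lambda(s)\asymp s^3$ and $\Lambda'(s)\asymp s^2$. This gives $\xi_k\asymp\lambda_k$ and $\xi_{k+1}-\xi_k\asymp k\lambda_k^{-2}=\lambda_k^{-1/2}$.

Since $\Lambda$ is even we may assume $\Re\zeta\ge0$. On $\Sigma$ we have $|\Lambda''(\zeta)|\le C(1+|\zeta|)$ with $C$ independent of $c_0\le\frac1{25}$. So for small $c_0$ the inequality $\Re\Lambda'(\zeta)\gtrsim(\Re\zeta)^2$ holds on the convex set $\Sigma\cap\{\Re\zeta\ge\xi_1/2\}$. Integration along the segment from $\xi_k$ to $\zeta$ gives $|\Lambda(\zeta)-k^2\omega^2|\gtrsim|\zeta-\xi_k|(|\zeta|+\xi_k)^2$ on this set. For $0\le\Re\zeta\le\xi_1/2$ and small $c_0$ we have $|\Lambda(\zeta)|\le\Lambda(\xi_1/2)+Cc_0<\omega^2$, so that $|\Lambda(\zeta)-k^2\omega^2|\gtrsim\lambda_k^3$. This proves the first inequality on $\Sigma$. The other two follow by taking real parts, again for small $c_0$.
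\end{proof}

\subsection{Details on Fourier multipliers}

\begin{proof}[Proof of Lemma~\ref{mult}]
(i) Let $K$ be the inverse Fourier transform of $m|_\R$. By Cauchy's theorem, for $\pm s>0$ we have $K(s)=\frac1{2\pi}\int e^{is\zeta}m(\zeta)\,d\zeta$, where the integral runs over $\partial\Sigma\cap\{\pm\Im\zeta>0\}$. This formula extends $K$ holomorphically to the double sector $|\Im s|\le\frac{c_0}2|\Re s|$, $s\ne0$, and there
\[
|K(s)|\le\int_{\partial\Sigma}e^{-\frac{c_0}2|\Re s|(1+|\Re\zeta|)}|m(\zeta)|\,|d\zeta| .
\]
Let $\mathcal C$ be a Lipschitz graph over $\R$ through $0$ with slope at most $c_0/2$. Since $d=c_0/4$, Fubini's theorem gives $\int_{\mathcal C}e^{d|\Re s|}|K(s)|\,|ds|\lesssim1$.

Given $z\in U$, choose $\mathcal C$ such that $z-\mathcal C$ lies in $U$ at a positive distance from $\partial U$. For instance, $z-\mathcal C$ can be the graph of a constant multiple of $\sigma$. By Cauchy's theorem $\int_{\mathcal C}K(s)f(z-s)\,ds$ does not depend on this choice. The same $\mathcal C$ serves for all nearby $z$, so the integral is holomorphic in $z$. For real $z$ it equals $m(D)f$. The norm estimate follows from $w(x)\lesssim e^{d|x-y|}w(y)$.

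(ii) The disc of radius $c_0/2$ about $\nu$ lies in $\Sigma$. By the maximum principle $|m^\nu(\zeta)|\lesssim(1+|\zeta-\nu|)^{-1}$ on $\Sigma$. The Cauchy--Schwarz inequality shows that (i) applies uniformly in $\nu$.

(iii) The kernel of $J(D)$ is $\xi_ke^{\mp\xi_ks}$ for $\pm\Re s>0$. Since $\xi_k\ge4d$, the argument in (i) applies to it. The functions $(\zeta/\lambda_k)J$ and $\zeta^j/(g+\tau\zeta^2)$, $j\le1$, satisfy the assumptions of (i). The cases $j=2$ follow from $(\zeta/\xi_k)^2J=2-J$ and $\tau\zeta^2/(g+\tau\zeta^2)=1-g/(g+\tau\zeta^2)$. Finally, $1-\tanh\zeta=e^{-\zeta}/\cosh\zeta$, and the inverse Fourier transform of $1/\cosh\zeta$ is $1/(2\cosh(\pi s/2))$. So the kernel of $1-\tanh D$ is $S(s-i0)$. Moving the contour we obtain
\begin{equation}\label{tanh}
(1-\tanh D)f(z)=
\begin{cases}
\int_\R S(-s-2di)f(z+s+2di)\,ds,&z\in U^-,\\[1mm]
2f(z)+\int_\R S(-s+2di)f(z+s-2di)\,ds,&z\in U^+,
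\end{cases}
\end{equation}
which shows that $\tanh\zeta$ is a bounded multiplier.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{elliptic}]
By Lemma~\ref{disp} the only poles of $M^{-1}$ in $\Sigma$ are the simple poles $\pm\xi$. They are cancelled by the subtracted term in \eqref{defE}, which equals $4\lambda\xi^3(\zeta^4-\xi^4)^{-1}vv^T$. On $\partial\Sigma$ we have $|\zeta|\gtrsim1$ and $|\zeta\pm\xi|\gtrsim|\zeta|+\lambda$. Hence $|\Lambda(\zeta)-k^2\omega^2|\gtrsim(|\zeta|+\lambda)^3$ there, and
\[
M^{-1}(\zeta)=\frac1{\Lambda(\zeta)-k^2\omega^2}\begin{pmatrix}\lambda^2\zeta\tanh\zeta&\lambda^3\omega\\\lambda^3\omega&\lambda(g+\tau\zeta^2)\end{pmatrix}.
\]
So $E=O(1)$ on $\partial\Sigma$. Since $E\to0$ at infinity, the maximum principle gives the same bound on $\Sigma$.

Let $m$ be one of the functions in the lemma. From the two explicit formulas we read off that on $\partial\Sigma$
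\[
m=m_0+O(|\zeta|/\lambda)\quad\text{for }|\zeta|\le\lambda,\qquad m=m_\infty+O(\lambda/|\zeta|)\quad\text{for }|\zeta|\ge\lambda .
\]
Here $m_0$ is a constant of size $O(1)$. Further $m_\infty=1/\tau$ for $(\zeta/\lambda)^2E_{11}$, $m_\infty=\tanh\zeta$ for $(\zeta/\lambda)E_{22}$, and $m_\infty=0$ otherwise. The second estimate also holds in $\Sigma$ for large $|\zeta|$. Thus
\[
m-\tfrac12m_0J-m_\infty\bigl(1-\tfrac12J\bigr)=O\bigl(\min\{|\zeta|/\lambda,\lambda/|\zeta|\}\bigr)\quad\text{on }\partial\Sigma .
\]
This function is a bounded multiplier by Lemma~\ref{mult}(i), and the two subtracted terms are bounded multipliers by Lemma~\ref{mult}(iii).
\end{proof}

\subsection{Details on the operator $R$}

\begin{proof}[Proof of Lemma~\ref{Rlemma}]
Let
\[
\rho_l(s)\coloneqq i(\partial_s+2i\xi_l)\,\partial_s\bigl[(1-e^{-2i\xi_ls})S(s)\bigr].
\]
The function in brackets is holomorphic for $|\Im s|<2$, and its Fourier transform is $\tanh(\nu+2\xi_l)-\tanh\nu$. Hence $\int_\R\rho_l(s)e^{-i\nu s}ds=r_l(\nu)$. For $|\Im s|\le1$ we have $|\rho_l(s)|\lesssim e^{4|\xi_l|}e^{-|\Re s|}$. A shift of the contour gives the bound for $r_l$.

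The poles of the two terms of $B$ at $z=y$ cancel, so $B$ is holomorphic for $|\Im z|,|\Im y|<\frac12$. For $|z-y|\ge\frac18$, Taylor's formula and the bounds for $p$ and $p'$ give
\[
B(z,y)=-\partial_y\bigl[(p(z)-p(y))S(z-y)\bigr]+O\bigl(\delta^2\jx^{4\kappa-2}e^{-|z-y|}\bigr).
\]
We insert the series for $p$, replace $P_l(y)$ by $P_l(z)$ and omit $P_l'(y)$. By \eqref{Pbound} and \eqref{sum} this yields
\[
B(z,y)=\sum_{l\ne0}P_l(z)e^{2i\xi_lz}\,\partial_s\bigl[(1-e^{-2i\xi_ls})S(s)\bigr]_{s=z-y}+O\bigl(\delta\jx^{4\kappa-2}e^{-|z-y|}\bigr).
\]
The remainder is holomorphic. By the maximum principle in $y$ the estimate therefore also holds for $|z-y|<\frac18$, provided $|\Im z|\le\frac14$. We differentiate with Cauchy's estimate and obtain, for $z\in U$ and $y\in\R$,
\[
i\partial_zB(z,y)=\sum_{l\ne0}P_l(z)e^{2i\xi_lz}\rho_l(z-y)+O\bigl(\delta\jx^{4\kappa-2}e^{-|x-y|}\bigr).
\]
This implies \eqref{R1}.

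For \eqref{R2} put $h=(D-\nu)a$. Then $a(y)=e^{i\nu(y-x)}a(x)+i\int_x^ye^{i\nu(y-y')}h(y')\,dy'$. Using this for real $y$ we find
\[
\int_\R\rho_l(z-y)a(y)\,dy=r_l(\nu)e^{i\nu(z-x)}a(x)+O\bigl(e^{4|\xi_l|}\|h\|_{\tilde w}/\tilde w(x)\bigr).
\]
Using it for $y=z$ we find $e^{i\nu(z-x)}a(x)=a(z)+O(e^{5d|\nu|}\|h\|_{\tilde w}/\tilde w(x))$. The factor $e^{5d|\nu|}$ is absorbed by $r_l(\nu)$. Summation over $l$ with \eqref{Pbound} and \eqref{sum} gives \eqref{R2}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AB} T. Alazard and P. Baldi, Gravity capillary standing water waves, \emph{Arch. Ration. Mech. Anal.} 217 (2015), 741--830.

\bibitem{AIT} T. Alazard, M. Ifrim and D. Tataru, A Morawetz inequality for gravity-capillary water waves at low Bond number, arXiv:1910.02529.

\bibitem{AZ} T. Alazard and C. Zuily, Virial theorems and equipartition of energy for water-waves, arXiv:2304.07872.

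\bibitem{BO} T. B. Benjamin and P. J. Olver, Hamiltonian structure, symmetries and conservation laws for water waves, \emph{J. Fluid Mech.} 125 (1982), 137--185.

\bibitem{BCLS} C. Blank, M. Chirilus-Bruckner, V. Lescarret and G. Schneider, Breather solutions in periodic media, \emph{Comm. Math. Phys.} 302 (2011), 815--841.

\bibitem{CGLS} W. Craig, M. Gazeau, C. Lacave and C. Sulem, Bloch theory and spectral gaps for linearized water waves, arXiv:1706.07417.

\bibitem{GGSZ} O. M. L. Gomide, M. Guardia, T. M. Seara and C. Zeng, On small breathers of nonlinear Klein--Gordon equations via exponentially small homoclinic splitting, \emph{Invent. Math.} 240 (2025).

\bibitem{GS} M. D. Groves and G. Schneider, Modulating pulse solutions for quasilinear wave equations, \emph{J. Differential Equations} 219 (2005), 221--258.

\bibitem{HL} W. A. Harris, Jr. and D. A. Lutz, Asymptotic integration of adiabatic oscillators, \emph{J. Math. Anal. Appl.} 51 (1975), 76--93.

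\bibitem{HAS} R. Harter, I. D. Abrahams and M. J. Simon, The effect of surface tension on trapped modes in water-wave problems, \emph{Proc. R. Soc. A} 463 (2007), 3131--3149.

\bibitem{survey} S. V. Haziot, V. M. Hur, W. A. Strauss, J. F. Toland, E. Wahl\'en, S. Walsh and M. H. Wheeler, Traveling water waves -- the ebb and flow of two centuries, \emph{Quart. Appl. Math.} 80 (2022), 317--401.

\bibitem{IPT} G. Iooss, P. I. Plotnikov and J. F. Toland, Standing waves on an infinitely deep perfect fluid under gravity, \emph{Arch. Ration. Mech. Anal.} 177 (2005), 367--478.

\bibitem{KR} S. Kohler and W. Reichel, Breather solutions for a quasi-linear $(1+1)$-dimensional wave equation, \emph{Stud. Appl. Math.} 148 (2022), 689--714.

\bibitem{LMS} C. Lacave, M. M\'enard and C. Sulem, Bloch--Floquet band gaps for water waves over a periodic bottom, arXiv:2403.00114.

\bibitem{McI} M. McIver, An example of non-uniqueness in the two-dimensional linear water wave problem, \emph{J. Fluid Mech.} 315 (1996), 257--266.

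\bibitem{Mei} C. C. Mei, Resonant reflection of surface water waves by periodic sandbars, \emph{J. Fluid Mech.} 152 (1985), 315--335.

\bibitem{MS} J. W. Milnor and J. D. Stasheff, \emph{Characteristic Classes}, Princeton University Press, 1974.

\bibitem{Mo} J. Moser, Convergent series expansions for quasi-periodic motions, \emph{Math. Ann.} 169 (1967), 136--176.

\bibitem{Na} S. N. Naboko, Dense point spectra of Schr\"odinger and Dirac operators, \emph{Theoret. and Math. Phys.} 68 (1986), 646--653.

\bibitem{PT} P. I. Plotnikov and J. F. Toland, Nash--Moser theory for standing water waves, \emph{Arch. Ration. Mech. Anal.} 159 (2001), 1--83.

\bibitem{Ru} V. P. Ruban, Water-wave gap solitons: an approximate theory and accurate numerical experiments, arXiv:0810.1125.

\bibitem{SK} H. Segur and M. D. Kruskal, Nonexistence of small-amplitude breather solutions in $\phi^4$ theory, \emph{Phys. Rev. Lett.} 58 (1987), 747--750.

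\bibitem{Si} B. Simon, Some Schr\"odinger operators with dense point spectrum, \emph{Proc. Amer. Math. Soc.} 125 (1997), 203--208.

\end{thebibliography}

\end{document}
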